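\documentclass[reqno, 12pt]{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Tlog}{T_{\log}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\eu}{eu}

\begin{document}

\title{Affine Lines and Cyclic Dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

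\begin{abstract}
We show that a smooth complex affine variety with vanishing first Chern class
has a cyclic dilation exactly when it is covered by affine lines, and that all
its Gutt--Hutchings capacities are then finite. Together with the nonvanishing
statement of the minimal model program, this proves the conjecture of Y.~Li that
log Kodaira dimension $-\infty$ forces a cyclic dilation. For Milnor fibres of
weighted homogeneous singularities no such input is needed. The proof carries
He's recursion for one-point descendants over to spaces of holomorphic discs
with a pole, and studies its denominators at large primes.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth connected complex affine variety of dimension $n\geq1$.
Write $X=Y\setminus D$, where $Y$ is smooth and projective and $D=\sum D_i$ has
simple normal crossings. The log Kodaira dimension $\bar\kappa(X)$ is the Iitaka
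dimension of $K_Y+D$. One calls $X$ \emph{$\A^1$-uniruled} if a general point lies
on the image of a nonconstant polynomial map $\C\to X$.

Intersecting $X$ with a large ball gives a Liouville domain $W$, whose completion
depends only on $X$ \cite[\S4b]{Seidel}. Let $CH(W)$ be its positive
$S^1$-equivariant symplectic homology over $\Q$, the Hamiltonian model of
linearized contact homology \cite{BO}. It carries the Bourgeois--Oancea map $U$
of degree $-2$, and a connecting map
$$\delta\colon CH(W)\longrightarrow H^*(W;\Q)\otimes H_*(\C P^\infty;\Q)$$
which takes $U$ to the cap product with the generator $u\in H^2(\C P^\infty)$
\cite[Proposition 3.1]{GH}. We say that $W$ has
\begin{itemize}
\item a \emph{higher dilation} \cite{Zhao} if $1\otimes[\C P^j]$ is in the image
of $\delta$ for all $j\geq 0$;
\item a \emph{cyclic dilation} \cite{Li,LiAudin} if $1\otimes[\C P^0]$ is in the
image of $\delta$;
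\item a \emph{semi-dilation} \cite{Zhou} if
$\langle\delta c,[pt]\otimes u^0\rangle\neq0$ for some $c$.
\end{itemize}
Each condition implies the next. The first makes all the Gutt--Hutchings capacities
of $W$ finite. The second says that the first capacity is finite. It is the case
$h=1$ of the definition in \cite{Li}, and amounts to a $k$-dilation for some $k$ in
the language of \cite{Zhou}. Work of Zhou \cite[Theorem 3.27]{Zhou} and McLean
\cite[Theorem 2.5, Lemma 7.1]{McLean} shows that these conditions restrict
the algebraic geometry of $X$.

\begin{thm}[Zhou, McLean]\label{ZM}
If $W$ has a semi-dilation, then $X$ is $\A^1$-uniruled and $\bar\kappa(X)=-\infty$.
\end{thm}

Li \cite[\S1 and \S6]{Li}, who works under the standing assumption $c_1=0$,
conjectured a converse: a smooth affine variety with $\bar\kappa=-\infty$ has a
cyclic dilation.

Our approach comes from a paper of He \cite{He}, who proved the recursion
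$$\langle\tau_l(\theta)\rangle(c)=\frac1l\langle\tau_{l-1}(\theta)\rangle(Uc)$$
for the descendants of a subcritical Stein domain. His idea is that the $l$-th
Taylor coefficient of a holomorphic plane has weight $l$ under rotation of the
domain, and that $U$ is the Euler class of this rotation. We apply this to the
Laurent coefficients of holomorphic discs with a pole, and obtain the following.

\begin{thm}\label{main}
Suppose that $c_1(X)=0$ in $H^2(X;\Q)$. The following are equivalent:
\begin{enumerate}
\item $K_Y+D$ is not pseudoeffective;
\item $X$ is $\A^1$-uniruled;
\item $W$ has a higher dilation;
\item $W$ has a cyclic dilation.
\end{enumerate}
With no assumption on $c_1(X)$, conditions \emph{(1)} and \emph{(2)} are equivalent
to the existence of a semi-dilation.
\end{thm}

The pair $(Y,D)$ satisfies \emph{nonvanishing} if pseudoeffectivity of $K_Y+D$
implies $\bar\kappa(X)\geq0$.

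\begin{cor}\label{cor}
\emph{(a)} If $c_1(X)=0$, $\bar\kappa(X)=-\infty$ and $(Y,D)$ satisfies
nonvanishing, then $W$ has a higher dilation, and hence a cyclic dilation.

\emph{(b)} Let $X=\{P=1\}\subset\C^{n+1}$, where $P$ has an isolated singularity and
is weighted homogeneous of degree $h$ with positive integer weights $q_0,\dots,q_n$.
Then the conditions of Theorem \ref{main} hold if and only if $\sum q_i>h$, if and
only if $\bar\kappa(X)=-\infty$.
\end{cor}

\begin{rmk}
Nonvanishing is classical for $n\leq3$ \cite{KMM}. Hashizume \cite{Hashizume} reduced
it in general to the case $D=0$, and a proof of that case in all dimensions is
given in the recent preprint \cite{OpenAI}. Granting that preprint, part (a) is
Li's conjecture in every dimension. Nothing else in this paper depends on it.
\end{rmk}

\begin{rmk}
Cyclic dilations were known on particular families. These include the examples of
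Seidel--Solomon \cite{SS}, the cubic threefold \cite{Li}, the varieties
$x_0^k+\dots+x_n^k=1$ with $k\leq n$ \cite{Zhou}, certain complements of divisors of
low degree \cite{ZhouArea}, and what can be built from them by Lefschetz
fibrations, products and exact embeddings. For higher dilations see \cite{Zhao} and
\cite[\S8]{FL}. Li regarded the general conjecture as probably too optimistic, and
proposed Milnor fibres as the safer case. Part (b) includes all Brieskorn varieties
$\sum x_i^{a_i}=1$ with $\sum1/a_i>1$. By \cite{LiAudin}, Theorem \ref{main} also
shows that in an $\A^1$-uniruled $X$ with $c_1(X)=0$ in $H^2(X;\Z)$, every closed
aspherical spin Lagrangian bounds a disc of Maslov index $2$ and positive area.
\end{rmk}

\begin{rmk}
Several other ideas enter the proof. Floer solutions with prescribed contact along
$D$ were introduced by Ganatra and Pomerleano \cite{GP}, under hypotheses which
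control bubbling. Semi-infinite cycles in Floer theory are studied in
\cite{Lipyanskiy}. Lemma \ref{chart} is an analytic version of a theorem of Drinfeld
\cite[\S6]{Drinfeld}. Budur \cite{Budur} uses that theorem to define a homology of
formal loops, in which closures of contact loci give cycles, and conjectures
that it agrees with symplectic cohomology. Our class $\sigma$ is modelled on
Givental's $J$-function \cite{Givental}, and its positivity is an affine form of the
Koll\'ar--Ruan argument for uniruled manifolds. Lemma \ref{smith} is an instance of
Smith localization, in the spirit of the Frobenius structures of \cite{BPS}.
\end{rmk}

\begin{rmk}
We use the idea of \cite{He} but not its theorem, and we need no virtual
perturbations. The analytic input is transversality, compactness and gluing for
Floer's equation in an exact manifold. When $c_1(X)$ is not torsion we prove only
the semi-dilation.
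\end{rmk}

Section 2 attaches a class $\sigma(\cC)\in H^*(W;\Q)[u,u^{-1}]$ to each algebraic
family $\cC$ of discs with a pole, and proves the recursion for these classes.
Section 3 shows that their principal parts lie in the image of $\delta$, and that
every $u^{-j-1}$ is a linear combination of them.

\section{Preliminaries}

\subsection{Equivariant Symplectic Homology}\label{floer}

We use the Borel model of \cite{BO} and \cite[\S5]{GH}, with Hamiltonians vanishing
on $W$ as in \cite[\S3]{Zhou}. Let $(W,\lambda)$ have nondegenerate boundary
$\{r=1\}$, where $r$ is the radial coordinate on the completion. Our conventions are
$S^1=\R/\Z$ and $d\lambda(\cdot,X_H)=dH$. The action of a loop $\alpha$ is
$\int\alpha^*\lambda-\int H\,dt$.

Given a unitary basis $b_0,\dots,b_L$ of $\C^{L+1}$, let
$\phi(w)=\sum j|\langle w,b_j\rangle|^2$ on $S^{2L+1}$. Choose a Hamiltonian
$H(t,x,w)\geq0$ with $H(t,x,e^{2\pi i\theta}w)=H(t+\theta,x,w)$, and compatible almost
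complex structures $J(t,x,w)$ with the same symmetry, such that
\begin{itemize}
\item on $W$, $H=0$ and $J$ is a fixed structure $J_0$;
\item $H$ is a small perturbation of a convex function of $r$;
\item for $r\geq3/2$, $J$ is cylindrical and $H-\tau r$ depends only on $w$, where
$\tau$ is not a Reeb period;
\item $H$ does not increase along $\nabla\phi$;
\item the $1$-periodic orbits $\alpha$ of $H(\cdot,\cdot,b_j)$ outside $W$ are
nondegenerate and have positive action.
\end{itemize}
A \emph{trajectory} is a pair $(\bar w(s),y(s,t))$ with
\begin{equation}\label{traj}
\bar w'=\nabla\phi(\bar w),\qquad \partial_sy+J(\partial_ty-X_H)=0,
\end{equation}
where $H$ and $J$ are evaluated at $\bar w(s)$. The action is nondecreasing in $s$.
For generic data, the pairs $(\alpha,j)$ generate a complex whose differential counts
rigid trajectories modulo $\R\times S^1$, with input at $s=+\infty$. The limit of its
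homology over $\tau$ and $L$ is $CH(W)$.

Put $z=e^{2\pi(s+it)}$, and let $\Gamma$ be a closed oriented manifold mapping to the
interior of $W$. Such cycles span $H_*(W;\Q)$. The number
$\langle\delta c,[\Gamma]\otimes u^j\rangle$ counts rigid trajectories with input $c$
for which $\bar w(-\infty)\in S^1b_j$ and $y$ extends over $z=0$ with value on $\Gamma$.

\subsection{Affine Varieties}\label{affine}

Condition (1) of Theorem \ref{main} does not depend on the compactification. We
choose $Y\subset\C P^N$ so that the hyperplane at infinity cuts out $\sum m_iD_i$
with all $m_i>0$ \cite[\S4b]{Seidel}. Thus $X\subset\C^N$. Write
$\Tlog=T_Y(-\log D)$.

Let $\lambda$ and $J_0$ be the restrictions to $X$ of the standard Liouville form and
complex structure of $\C^N$. Let $W\subset\{|x|\leq R_0\}$ be a small perturbation of
the intersection of $X$ with a large ball. The Liouville field is the tangential part
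of $x/2$. Hence $X$ is the completion of $W$, and
\begin{equation}\label{radial}
|x|^2\leq R_0^2\,r\qquad\text{for } r\geq1.
\end{equation}

Let $F$ be a vector of generators of the ideal $I$ of $X$. The normal sequence of $X$
splits, since $X$ is affine. So there is a polynomial map
$\Phi=GF\colon\C^N\to\C^N$, with $G$ a polynomial matrix, such that
$$\Pi(x)=1-d\Phi(x)$$
is a projection onto $T_xX$ for $x\in X$. The entries of $F(x-\Phi(x))$ vanish to
second order along $X$, so they lie in $I^2$:
\begin{equation}\label{quadratic}
F(x-\Phi(x))=Q(x)\bigl(F(x),F(x)\bigr)
\end{equation}
with $Q$ polynomial. Let $e\geq1$ bound the degrees of $F$, $G$, $\Phi$ and $Q$.

Let $X_d$ be the set of points lying on a nonconstant polynomial curve in $X$ of
degree at most $d$. It is closed, and its formation commutes with specialization,
because it is the image of a closed subscheme of the product of $X$ with a weighted
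projective space. Since $\C$ is uncountable, $X$ is $\A^1$-uniruled exactly when
$X_d=X$ for some $d$.

The next lemma is a case of log bend and break, for which see \cite{KM} and the recent
paper \cite{CT}. We claim no novelty for it. For affine $X$ the method of
Miyaoka--Mori \cite{MM} gives a short proof.

\begin{lem}\label{bend}
If $K_Y+D$ is not pseudoeffective, then $X$ is $\A^1$-uniruled.
\end{lem}

\begin{proof}
By \cite{BDPP} there is a covering family of curves $f\colon\Sigma\to Y$, with $\Sigma$
smooth of genus $g$, such that $b=-(K_Y+D)\cdot\Sigma>0$. Let $h$ be their degree, and
fix $d>nh/b$. Suppose $X_d\neq X$, and take a member which meets $X\setminus X_d$.
Specialize to positive characteristic keeping this property, and compose $f$ with a
Frobenius map of large degree $q$.

Choose $l=\lfloor(qb-1)/n\rfloor+1-g$ points $c_i$ mapping to $X\setminus X_d$. The
deformations of $f$ fixing each $f(c_i)$ have dimension at least
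$-\deg f^*K_Y+n(1-g-l)$. Fixing the divisors $f^*D_i$ as well imposes $\deg f^*D$
equations, and leaves dimension at least $qb+n(1-g-l)\geq1$. These deformations lie in
the vector space of $N$-tuples of functions on $\Sigma$ with poles bounded by
$f^*\sum m_iD_i$. A curve in a vector space has a branch at infinity
$$f_t=t^{-a}(f_0+tf_1+\cdots),\qquad a>0,\quad f_0\neq0.$$
A nonzero entry of $f_0$ has at most $qh$ zeros, and $qh/l<d$ for large $q$. As
$f_t(c_i)$ is constant, $f_0$ vanishes at every $c_i$, and at one of them to order
$d'\leq d$. Expand $f_t=f(c_i)+\sum_{j\geq1}a_j(t)z^j$ there, and let $\rho$ be the
maximum of $-\ord_t(a_j)/j$. We have $\ord_ta_j\geq-a$, with equality for $j=d'$, so
the maximum is attained only for $j\leq d'$. Setting $t=0$ in $f_t(t^\rho z)$ gives a
nonconstant polynomial curve of degree at most $d$ through $f(c_i)$. This is a
contradiction.
\end{proof}

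\subsection{Discs with a Pole}

Let $\Delta=\{|z|\geq1\}\cup\{\infty\}$, with coordinate $\zeta=1/z$. Let $\cA$ be the
Banach algebra of boundary values of $W^{1,4}$ functions on $\Delta$, and
$\cO\subset\cA$ the subalgebra coming from holomorphic functions. Set
$$\cB_d=z^d\cO^N,\qquad \cZ_d=\{\gamma\in\cB_d: F(\gamma)=0\}.$$
For $\gamma=\sum_{j\leq d}a_jz^j$, call $(a_j)_{j\geq-M}$ the \emph{$M$-jet} of
$\gamma$. The circle acts by rotating $z$, so that $a_j$ has weight $j$. On jets this
extends to an action of $\C^*$.

Each $\gamma\in\cZ_d$ is a holomorphic disc $\Delta\to Y$ which can meet $D$ only at
$\zeta=0$. Let $v=(v_i)$ be its vector of intersection numbers with the $D_i$. Its
pole order is $|v|=\sum m_iv_i$. Let $\cZ(v)$ be the set of discs with given $v$.

Holomorphic discs in $Y$ form a complex Banach manifold on which evaluation of jets at
$\zeta=0$ is a submersion, since bundles on a disc are trivial. On the discs of pole
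order exactly $|v|$, the map $[\zeta^{|v|}:\zeta^{|v|}\gamma]$ to $\C P^N$ and the
element $\gamma$ depend holomorphically on each other. It follows that $\cZ(v)$ is open
and closed in $\cZ_{|v|}\setminus\cZ_{|v|-1}$, and is a complex submanifold with
tangent spaces $H^0(\Delta,\gamma^*\Tlog)$.

For large $M$, let $J^M(v)$ be the variety of jets of order $M$ of arcs in $Y$ with
contact vector $v$. The map $\cZ(v)\to J^M(v)$ is a submersion. Let $D_v\subset Y$
consist of the points lying on exactly those $D_i$ with $v_i>0$. \'Etale coordinates
adapted to $D$ show that
\begin{equation}\label{bundle}
J^M(v)\longrightarrow D_v
\end{equation}
is Zariski locally trivial, with fibre $(\C^*)^a\times\C^b$ on which $\C^*$ acts
diagonally. Jets in $Y$ and Laurent jets determine each other by algebraic formulas,
up to a bounded loss of order.

\begin{defn}
A subset of $\cZ_d$ is \emph{constructible} if it is defined by a $\C^*$-invariant
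constructible condition on some $M$-jet. Let $S\subset J^M(v)$ be smooth, irreducible,
locally closed and invariant, and let $\cC^\circ\subset\cZ(v)$ be its preimage. The
closure $\cC=\cC(v,S)$ of $\cC^\circ$ is an \emph{arc variety} of pole order $|v|$.
\end{defn}

The set $\cC$ depends only on the closure $\bar S$ of $S$ in $J^M(v)$, so we also write
$\cC(v,\bar S)$. The manifold $\cC^\circ$ is nonempty and connected. Indeed, in local
coordinates a path in $S$ lifts to a path of germs with prescribed ends and a common
radius of convergence, and rescaling $\zeta$ moves this path into $\cC^\circ$. Every
constructible set is a finite disjoint union of such manifolds.

\begin{lem}\label{chart}
Let $\gamma_0\in\cZ_d$ and $M\geq0$. In a suitable holomorphic chart of $\cB_d$ at
$\gamma_0$, the set $\cZ_d$ is a product $B\times A$ of a Banach ball and a finite
dimensional analytic set, and the $M$-jet depends only on the factor $A$.
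\end{lem}

\begin{proof}
The idempotent $\Pi_0=\Pi(\gamma_0)$ is meromorphic on $\Delta$. Its image extends over
$\zeta=0$ as a subbundle, which near $\zeta=0$ is the image of a holomorphic idempotent
$\pi_0$. Note that $\pi_0=\Pi_0+\Pi_0\pi_0(1-\Pi_0)$. Replacing $\pi_0$ on the right by
a Taylor polynomial of high order gives an idempotent $\pi$ with entries in $\cO$ and
with the same image as $\Pi_0$.

Let $l=M+ed+1$. For $\xi\in\zeta^l\pi\cO^N$, consider the vector field
$\gamma\mapsto\Pi(\gamma)\xi$ on $\cB_d$. It equals $\xi$ at $\gamma_0$. Its flow
preserves the $M$-jet. It also preserves $\cZ_d$, because for each $z$ the vector field
$\Pi(x)\xi(z)$ is tangent to $X$. Choose a closed complement $E$ of $\zeta^l\pi\cO^N$ in
$\cB_d$ which contains $(1-\pi)\cO^N$ with finite codimension. Flowing from
$\gamma_0+\xi'$ for time one defines a chart
$(\xi,\xi')\in\zeta^l\pi\cO^N\times E$, in which $\cZ_d=B\times A$ with
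$A=\{\xi':\gamma_0+\xi'\in\cZ_d\}$.

The map $\xi'\mapsto\zeta^l(1-\pi)\Phi(\gamma_0+\xi')$ from $E$ to $(1-\pi)\cO^N$
vanishes on $A$. Its derivative at $0$ is multiplication by $\zeta^l$ on
$(1-\pi)\cO^N$, so it is Fredholm. Hence near $0$ the set $A$ lies in a finite
dimensional complex submanifold, in which it is a common zero set of holomorphic
functions.
\end{proof}

We call the sets $B\times\{a\}$ \emph{leaves}, and always take $M$ so large that the
sets $\cZ(v)$ and $\cC^\circ$ under discussion are unions of leaves. A leaf then has
finite codimension in its stratum $\cZ(v)$. In a chart we have
$\cC^\circ=B\times A^\circ$ and $\cC=B\times A'$, where $A'$ is analytic and $A^\circ$
is a manifold which is Zariski open and dense in $A'$.

In a small chart, trivialize $\gamma^*TX$ over the circle, continuously in $\gamma$.
Let $\deg\gamma$ be the degree of $\gamma^*\Tlog$ on $\Delta$ relative to this
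trivialization. By Riemann--Roch, the projection $T_\gamma\cZ(v)\to\cO^n$ which drops
the positive powers of $z$ is Fredholm of index $\deg\gamma$. Its restrictions to the
leaves form a continuous family of Fredholm operators, and so have constant index.
Therefore
\begin{equation}\label{dim}
\dim_\gamma A^\circ=\deg\gamma-\codim S+\mathrm{const},
\end{equation}
where the constant depends only on the chart.

If $c_1(X)=0$ in $H^2(X;\Q)$, we fix rational numbers $k_i$ with
$c_1(\Tlog)=\sum k_i[D_i]$, and put
$$k(v)=\sum k_iv_i,\qquad k(\cC)=k(v)-\codim S.$$
Two discs with nearby boundaries form a sphere in $Y$, which shows that
$\deg\gamma-k(v)$ is constant on a chart. So in this case $A'$ has pure dimension
$k(\cC)+\mathrm{const}$.

\begin{lem}\label{newton}
Let $d\geq1$, and let $\gamma_\nu\in\cB_d$ converge to $\gamma\in\cZ_d$. Suppose that
each $\gamma_\nu$ has the same $(M+3ed)$-jet as a formal Laurent series solution of
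$F=0$. Then for large $\nu$ there are $\gamma'_\nu\in\cZ_d$, converging to $\gamma$,
with the same $M$-jets as $\gamma_\nu$. Any rotation which fixes $\gamma_\nu$ also
fixes $\gamma'_\nu$.
\end{lem}

\begin{proof}
Iterate the map $x\mapsto x-\Phi(x)$, starting from $\gamma_\nu$. Since
$F(\gamma_\nu)\to0$, equation \eqref{quadratic} shows that for large $\nu$ the
iteration converges in $\cA^N$ to a zero $\gamma_\nu'$ of $F$, at distance
$O(\|F(\gamma_\nu)\|)$ from $\gamma_\nu$. The entries of $F(\gamma_\nu)$ lie in
$\zeta^{M+2ed}\cO$. By \eqref{quadratic} this persists along the iteration, and every
correction lies in $\zeta^{M+ed}\cO^N$. The construction commutes with rotations.
\end{proof}

\begin{lem}\label{closure}
The closure of a constructible set is constructible.
\end{lem}

\begin{proof}
Let the set be defined by a condition on $M$-jets. Let $T$ consist of the
$(M+3ed)$-jets of formal solutions with pole order at most $d$ which satisfy this
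condition. It is constructible, being a finite union of images of constructible
subsets of the $J^{M'}(v)$. Every $\gamma$ in the closure has its jet in $\bar T$.
Conversely, suppose that the jet of $\gamma\in\cZ_d$ is a limit of points $t_\nu\in T$.
Replace the jet of $\gamma$ by $t_\nu$, keeping the other coefficients, and apply Lemma
\ref{newton}.
\end{proof}

\subsection{The Recursion}\label{segre}

For $x\in X$, let $\exp_x$ be the local inverse of the map $X\to T_xX$,
$x'\mapsto\Pi(x)(x'-x)$. Consider the equivariant vector bundle
$$\V=\V(d,m)=\V_+\oplus\V_-,\qquad \V_+=\bigoplus_{j=1}^dz^jTX,\qquad
\V_-=\bigoplus_{j=1}^mz^{-j}TX.$$
For an arc variety $\cC\subset\cZ_d$, put
$$C=\{(x,\xi)\in\V:\ \text{the loop }\exp_x\xi(z)\text{ lies in }\cC\}.$$
We regard this as a germ of an invariant analytic set along the zero section over $W$.

A loop $\gamma$ near a constant one determines a unique nearby $x\in X$ with
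$\Pi(x)(a_0-x)=0$. The set $C$ is cut out of $\cC$ by asking that $\Pi(x)(\gamma-x)$
have no terms beyond $\zeta^m$. The leaf through a constant loop has tangent space
$\zeta^l\cO\otimes T_xX$, so for $m\geq l$ this equation is transverse along the leaves.
We always take $m$ that large. Then $C$ is locally the product of $A'$ with a finite
dimensional ball. Comparing with $\cZ_0$ in \eqref{dim} gives
\begin{equation}\label{dimC}
\dim_\gamma C=n+nm+\deg\gamma-\codim S\qquad(\gamma\in\cC^\circ),
\end{equation}
where we use the trivialization coming from the constant loop.

\begin{defn}
Let $[C]\in H^*_{S^1}(W;\Z)=H^*(W;\Z)[u]$ be the sum of the equivariant classes of the
irreducible components of $C$. With $\eu$ denoting the equivariant Euler class, set
$$\sigma(\cC)=\frac{[C]}{\eu(\V_+)}\in H^{\mathrm{even}}(W;\Q)[u,u^{-1}].$$
\end{defn}

This does not depend on $m$, by the transversality just noted. It does not depend on
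$d$, since raising $d$ multiplies numerator and denominator by the same Euler class.
If $c_1(X)=0$ rationally, then by \eqref{dimC}
\begin{equation}\label{homog}
\sigma(\cC)=\sum_j\sigma_j(\cC)\,u^{-k(\cC)-j},\qquad\sigma_j(\cC)\in H^{2j}(W;\Q),
\end{equation}
and $\sigma(\cC)=0$ unless $k(\cC)$ is an integer. Here is our form of He's recursion.

\begin{prop}\label{recursion}
Suppose $c_1(X)=0$ rationally. Let $\cC=\cC(v,S)$, and let $g$ be a nonzero rational
function of weight $l$ on $S$. Then
$$l\,u\,\sigma(\cC)=\sum_{S'}\ord_{S'}(g)\,\sigma(\cC(v,S'))+\sum_in_i\,\sigma(\cC_i).$$
Here $S'$ runs over the prime divisors of $\bar S$, the $n_i$ are integers, and the
$\cC_i$ are finitely many arc varieties of smaller pole order.
\end{prop}

\begin{proof}
The function $g$ is a quotient of homogeneous polynomials in the Laurent coefficients.
The maps $J^{M'}(v)\to J^M(v)$ are affine space bundles, so after raising $M$ we may
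assume that $g$ is such a polynomial. It vanishes on no open subset of $\cC$, since
$\cC^\circ$ is connected and dense.

By Lemma \ref{closure}, $\cC\cap\{g=0\}$ is constructible, and so is a finite disjoint
union of manifolds $\cC_i^\circ$. In each chart it is a hypersurface in the pure
dimensional set $A'$. Hence it is the union of those $\cC_i$ with
$k(\cC_i)=k(\cC)-1$. The order of $g$ along such a $\cC_i$ can be computed on any finite
dimensional slice transverse to the leaves. It is locally constant on $\cC_i^\circ$,
and therefore constant. If $\cC_i^\circ\subset\cZ(v)$ it is the corresponding order on
$\bar S$, because $\cZ(v)\to J^M(v)$ is a submersion. Otherwise $\cC_i$ has smaller pole
order.

The same multiplicities give the divisor of $g$ on the slice $C$. As $g$ has weight
$l$, the equivariant class of this divisor is $lu[C]$.
\end{proof}

\begin{prop}\label{positive}
Suppose $X$ is $\A^1$-uniruled. Then $K_Y+D$ is not pseudoeffective, and for
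arbitrarily large $k$ there is an arc variety $\cC$ such that the coefficient of
$u^{-k}$ in $\langle\sigma(\cC),[pt]\rangle$ is positive.
\end{prop}

\begin{proof}
Let $k$ be the dimension of the space of polynomial maps $f\colon\C\to X$ of degree at
most $d$ with $f(0)$ a given general point. Composing with polynomials
$\C\to\C$ which vanish at $0$ shows that $k\to\infty$ with $d$.

There is an irreducible family of such maps, with constant contact vector $v$ and of
dimension $n+k$, on which $f\mapsto f(0)$ is dominant. Take a general member $f$ with
$x=f(0)$ in the interior of $W$. The tangent space to the family at $f$ injects into
$H^0(\C P^1,f^*\Tlog)$ and surjects onto $T_xX$. So $f^*\Tlog$ has no negative summand,
and its degree $k'$ satisfies $n+k'=h^0(f^*\Tlog)\geq n+k$. For $k>0$ this gives a
covering family on which $K_Y+D$ is negative.

Let $\cC$ be the closure of the component of $\cZ(v)$ containing $f$, and let $C'$ be
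the part of $C$ of dimension $n+nm+k'$. By \eqref{dimC}, $C'$ contains $f(tz)$ for small
$t$. The points of $C'$ in the fibre $\V_{+,x}$ are polynomial curves through $x$, so
they form a set of dimension at most $k$. The codimension of $\V_{+,x}$ in $\V$ is
$n+nm$. Hence $k'=k$, and the intersection is proper and nonempty. The restriction of
$[C']$ to $x$ is therefore the class of a nonzero effective invariant cycle in
$\V_{+,x}$. All weights there are positive, so this class is a positive multiple of
$u^{nd-k}$.
\end{proof}

\section{Proof of Main Theorem}

\subsection{Floer Cycles}

The first step makes no assumption on $c_1(X)$.

\begin{prop}\label{cycle}
For every arc variety $\cC$ there is a class $c\in CH(W)$ such that
$$\langle\delta c,\eta\otimes u^j\rangle
=\pm\Res_{u=0}u^j\langle\sigma(\cC),\eta\rangle$$
for all $j\geq0$ and all homogeneous $\eta\in H_*(W;\Q)$. The sign depends only on $j$
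and the degree of $\eta$.
\end{prop}

\begin{proof}
If $\cC\subset\cZ_0$ then $\sigma(\cC)$ is a polynomial in $u$, and we take $c=0$. So
let $\cC$ have pole order $d\geq1$. Fix cycles $\Gamma$ which give a basis of
$H_*(W;\Q)$.

\smallskip\noindent\emph{Step 1: the boundary condition.}
Since $a_j$ has weight $j$, its $j$-th root can serve as the Borel parameter. Let
$L+1=Nd$, and let $\widetilde\cC$ be the set of pairs
$(w,\gamma)\in(\C^{L+1}\setminus0)\times\cC$ with
$$a_{j,i}(\gamma)=w_{j,i}^{\,j}\qquad(1\leq j\leq d,\ 1\leq i\leq N).$$
It is invariant when the circle acts on $w$ by scalars. Remove from $\cC^\circ$ the
zeros of those $a_{j,i}$ above which do not vanish identically. The part
$\widetilde\cC^\circ$ of $\widetilde\cC$ over what remains is a covering of some degree
$\nu>0$.

Locally $\widetilde\cC$ is again the product of a ball $B$ with an analytic set. In that
analytic set, the frontier of the $\ell$-dimensional part of $\widetilde\cC^\circ$ is a
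locally finite union of complex manifolds of dimension less than $\ell$. Cover
$\widetilde\cC$ by countably many charts, and refine these manifolds so that each lies
over a single $\cZ(v)$. We call their products with $B$ \emph{frontier strata}. A
\emph{stratum} is a frontier stratum or $\widetilde\cC^\circ$.

Let $O_j$ be the set of $w\neq0$ for which $w/|w|$ flows back to $b_j$. Modulo $\R_+$
it is the open cell of a linear subspace of codimension $j$ in $\C P^L$. For a generic
unitary basis, the map $w$ is transverse to every $O_j$ on every stratum.

\smallskip\noindent\emph{Step 2: the equation.}
Take generic data $(H,J)$ as in Section \ref{floer}, with slope $\tau>\pi dR_0^2$. For
large $R_1$, replace $\tau r$ by a concave function which equals $\tau r$ for
$r\leq R_1$ and is constant for $r\geq R_1+1$. Let $R^2=R_0^2(R_1+1)$, and change $J$ in
$\{r>3\}$ so that $J=J_0$ for $|x|\geq R$.

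Trajectories with both ends in $\{r<2\}$ stay there, by the argument of
\cite[Lemma 7.2]{AS}. So the complex and the map $\delta$ are unchanged. The new orbits
have action at most $-\mu R_1+O(1)$, where $\mu>0$ is the distance from $\tau$ to the
set consisting of $0$ and the Reeb periods. For large $R_1$ these actions are negative,
and by \eqref{radial} there is a constant $H_\infty$ with
\begin{equation}\label{height}
H\geq H_\infty>\pi d(R^2+1)+1\qquad\text{for }|x|\geq R.
\end{equation}

Let $\beta(s)$ decrease from $1$ for $s\leq-2$ to $0$ for $s\geq-1$. Put
$H_s=\beta H+K$, where $K(s,t,x,w)$ is a small equivariant perturbation supported in
$\{-2<s<-1,\ |x|<R\}$. Let $J_s$ pass equivariantly from $J$ to $J_0$ over the same
interval, with $J_s=J_0$ on $W$ and for $|x|\geq R$.

A \emph{solution} consists of $(w,\gamma)\in\widetilde\cC$ and a pair $(\bar w,y)$ on
$\{s\leq0\}$ which satisfies \eqref{traj} for $(H_s,J_s)$, with
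$$\bar w(0)=w/|w|,\qquad y|_{s=0}=\gamma,\qquad w\in O_j.$$
At the negative end we ask either that $y$ converge to a generator $(\alpha,j)$, or that
$y$ extend over $z=0$ with value on $\Gamma$. Since $y$ is holomorphic near $s=0$, it
continues by $\gamma$ to a smooth map on $\C^*$.

\smallskip\noindent\emph{Step 3: an a priori bound.}
Choose a nondecreasing function $\chi\leq R^2+1$ with $\chi(t)=t$ for $t\leq R^2$. Let
$\lambda'=\chi(|x|^2)\lambda/|x|^2$. Then $\lambda'=\lambda$ for $|x|\leq R$, and
$d\lambda'$ is nonnegative on complex lines, because $\log|x|^2$ is plurisubharmonic.
Where $|y|\geq R$ we have $X_{H_s}=0$ and $J_s=J_0$. Hence the derivative of
$\int y(s,\cdot)^*\lambda'-\int H_s\,dt$ is at least $\int|\beta'|H\,dt$, up to an error
from $K$ whose integral we may assume is less than $1$. This quantity is nonnegative at
$s=-\infty$. Its limit at $s=+\infty$ is at most $\pi d(R^2+1)$. So
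$$\iint|\beta'|\,H\,ds\,dt\leq\pi d(R^2+1)+1.$$
As $\iint|\beta'|=1$, it follows from \eqref{height} that $|y|<R$ on a subset of
$\{-2<s<-1\}$ whose area in the $z$-plane is at least a uniform constant $\varsigma>0$.

The function $\psi=\log^+(|y|/R)$ is subharmonic on $\C$ and grows at most like
$d\log|z|$. Let $\psi(z_0)$ be its maximum on the unit disc. The maximum principle gives
$\psi\leq\psi(z_0)+d\log^+|z|$. The mean value inequality on $\{|z-z_0|\leq2\}$ then
gives
$$\psi(z_0)\leq\Bigl(1-\frac{\varsigma}{4\pi}\Bigr)\bigl(\psi(z_0)+d\log3\bigr).$$
Thus $y$ is uniformly bounded on $\{|z|\leq2\}$. Cauchy's estimates bound $w$ and all
derivatives of $\gamma$ on the unit circle, and hence the energy of $y$ on $\{s\leq0\}$.

There is no bubbling, since $X$ is exact. So a sequence of solutions with
$|w|\geq\epsilon>0$ has a subsequence converging to a solution followed by a chain of
trajectories. Along it $\gamma$ converges in $\cB_d$, and the limit lies in the closed
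set $\cC$. The action is nonnegative for $s\leq-2$, so the new orbits do not occur.
Breaking at a point of $W$ can only split off a trajectory with $y$ constant, that is,
a gradient line in $\C P^L$. This has codimension at least two.

\smallskip\noindent\emph{Step 4: small poles.}
Let $K=0$, and consider solutions with $|w|\to0$. Since
$\int\gamma^*\lambda=\pi\sum j|a_j|^2$, the energy and the action at the negative end
both tend to zero. So the negative end is eventually on $\Gamma$, and
$\partial_sy\to0$ uniformly. As long as $y$ stays in $W$ it is holomorphic. The loops
$y(s,\cdot)$ are then short, and by the maximum principle they are close to the value at
$z=0$. Thus $y$ never leaves $W$.

Therefore, for small $\epsilon$, every solution with $|w|=\epsilon$ is a small
holomorphic disc centred on $\Gamma$. Fix such an $\epsilon$ which is a regular value of
$|w|$ on the preimage of each $O_j$ in each stratum. By Step 3, for small $K$ the
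solutions with $|w|=\epsilon$ are still small discs centred on $\Gamma$.

\smallskip\noindent\emph{Step 5: the cycle.}
Up to finitely many dimensions, the tangent space of a stratum is
$H^0(\Delta,\gamma^*\Tlog)$. With that boundary condition, the linearized equation is
equivalent to a Cauchy--Riemann operator on the surface obtained by attaching $\Delta$.
So the problem is Fredholm on every stratum. The boundary condition is complex linear.
After capping off the negative end, the operator therefore deforms through compact
terms to a complex linear one. This orients the solution spaces relative to the
orientation lines of the orbits, or to $\Gamma$, compatibly with gluing.

By Step 3 each solution enters the region where $K$ may be varied, and equivariance is
no restriction on $K$ because the circle acts freely on $w$. By unique continuation and
the Sard--Smale theorem, for generic $K$ the solutions on all strata are regular, with
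or without the condition $|w|=\epsilon$.

Let $\M^i_j(\alpha)$ and $\M^i_j(\Gamma)$ be the spaces of solutions of index $i$ on
$\widetilde\cC^\circ$ with $|w|\geq\epsilon$. In a chart, the index on a stratum
$B\times A_1$ is $2\dim_\C A_1$ plus a term which involves only the leaf. That term is
constant in families and additive under breaking. So passing to a frontier stratum
lowers the index by at least two, and cannot happen for $i\leq1$.

Hence $\M^0_j(\alpha)$ is finite. The only ends of the one dimensional spaces consist of
an element of some $\M^0_{j'}(\alpha')$ and one rigid trajectory. Each such pair occurs
once, by the usual gluing theorem. Gluing takes place at the negative end, and the
boundary condition is smooth there. Put
$$c'=\sum\#\M^0_j(\alpha)\cdot(\alpha,j).$$
By Step 4 the spaces $\M^1_j(\alpha)$ have no boundary at $|w|=\epsilon$, so $c'$ is a
cycle. The spaces $\M^1_j(\Gamma)$ show that
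$\pm\langle\delta c',[\Gamma]\otimes u^j\rangle$ is the signed number $N_j(\Gamma)$ of
their points with $|w|=\epsilon$.

\smallskip\noindent\emph{Step 6: the count.}
Write a small disc centred at $x\in\Gamma$ as $y=\exp_x\xi$, with $\xi$ vanishing at
$z=0$. For $K=0$ the equation is $\bar\partial\xi=0$. Its solutions with $|w|=\epsilon$
and with $[w]$ in the closure of the cell of $O_j$ form a compact set. The number
$N_j(\Gamma)$ may be computed with any small generic equivariant perturbation, since
Step 5 applies to a homotopy of perturbations. We use
$$\bar\partial\Bigl(\xi-\sum_{i=1}^m\theta_i\,\bar z^{\,i}\Bigr)=0,$$
where $\theta(x,w)$ is a small equivariant section of $\V_-$.

On the circle $\bar z=z^{-1}$. So the solutions are the points of $C$ over $\Gamma$,
together with a choice of $w\in O_j$ with $|w|=\epsilon$, whose component in $\V_-$
equals $\theta$. The equation defining $C$ is holomorphic and transverse along the
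leaves. Hence regularity and signs are those of this finite dimensional problem.

It follows that $\pm N_j(\Gamma)/\nu$ is the integral of $u^j$ over the quotient by
$S^1$ of the level $|w|=\epsilon$ in the equivariant intersection class
$C\cdot(\V_+|_\Gamma)$. This class is supported on the cone of polynomial curves. There
the levels of $|w|$ and the spheres of $\V_+$ are both cross-sections of the rays
$f(tz)$, $t>0$, so we may use the spheres instead. The residue formula for a weighted
projective bundle gives
$$\pm\frac{N_j(\Gamma)}{\nu}=\int_{S(\V_+|_\Gamma)/S^1}u^j[C]
=\Res_{u=0}\int_\Gamma\frac{u^j[C]}{\eu(\V_+)}.$$
This includes $j>L$, where $O_j$ is empty. Take $c=[c']/\nu$.
\end{proof}

\subsection{Denominators}

Propositions \ref{positive} and \ref{cycle} give elements in the image of $\delta$ with
nonzero component in $H^0(W)$. To get a dilation we must cancel their other components.
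In this subsection we assume that $c_1(X)=0$ rationally, and we set $u=1$.

Let $V_k\subset H^{\mathrm{even}}(W;\Q)$ be spanned by the $\sigma(\cC)$ with
$k(\cC)\geq k$. These finite dimensional spaces decrease with $k$. So there are $V$ and
$k_0\geq n+2$ with $V_k=V$ for all $k\geq k_0$. We will show that $V$ is graded.

Let $p>d\geq1$ be prime. The map $\iota(\gamma)(z)=\gamma(z^p)$ identifies $\cZ_d$ with
the set of points of $\cZ_{pd}$ fixed by $\mu_p\subset S^1$. Call a class
\emph{$p$-integral} if it comes from $H^*(W;\Z_{(p)})$. Congruences refer to this
lattice. We use the following observation twice.

\smallskip\noindent$(*)$ \emph{Let $\widehat\cC\subset\cZ_{pd}$ be an arc variety on
which $a_j=0$ for all $j\geq-M-3epd$ prime to $p$. Then each fixed point of
$\widehat\cC$ is a limit of fixed points of $\cZ_{pd}$ whose $M$-jets are $M$-jets of
points of $\widehat\cC^\circ$.}

\smallskip\noindent To see this, approximate the fixed point from $\widehat\cC^\circ$,
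average over $\mu_p$, and apply Lemma \ref{newton}.

\begin{lem}\label{smith}
Let $k$ be an integer.

\emph{(a)} Let $\widehat\cC\subset\cZ_{pd}$ be an arc variety whose fixed set lies in a
finite union of sets $\iota(\cC')$ with $k(\cC')\leq k$. Then every
$p^{k+j}\sigma_j(\widehat\cC)$ is $p$-integral.

\emph{(b)} For each arc variety $\cC\subset\cZ_d$ with $k(\cC)=k$, there is such a
$\widehat\cC$ with $p^{k+j}\sigma_j(\widehat\cC)\equiv\pm\sigma_j(\cC)\pmod p$ for all $j$.
\end{lem}

\begin{proof}
(a) Compute $\sigma(\widehat\cC)$ using $\widehat C\subset\V(pd,pm)$. This bundle is the
sum of its fixed part $\V(d,m)$ and a bundle $\V'=\V'_+\oplus\V'_-$ with weights prime
to $p$. Since $TX\subset\C^N$, the fixed part is cut out by finitely many linear
functions, each of weight $l$ prime to $p$. Take these in turn. For each, replace every
component on which it is not identically zero by its divisor, divided by $lu$. In the
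equivariant Borel--Moore homology of $\widehat C$ we obtain
\begin{equation}\label{cut}
u^b[\widehat C]=\sum_ic_i\,u^{b_i}[C_i],\qquad c_i\in\Z_{(p)},
\end{equation}
where the $C_i$ are distinct irreducible invariant analytic subsets of the fixed set.
Write $\dim C_i=n+nm+\kappa_i$. Then $\kappa_i\leq k$.

View $C_i$ in $\V(d,m)$, with the usual circle action on that bundle. There
$[C_i]/\eu(\V_+)=\sum_js_{i,j}u^{-\kappa_i-j}$. The classes $s_{i,j}\in H^{2j}$ are
$p$-integral, because $p>d$. Passing through $\iota$ replaces $u$ by $pu$, and pushing
forward to $\V(pd,pm)$ multiplies by $\eu(\V')$. So at $u=1$,
\begin{equation}\label{frob}
\sigma(\widehat\cC)=\eu(\V'_-)\sum_{i,j}c_i\,p^{-\kappa_i-j}s_{i,j}.
\end{equation}
The class $\eu(\V'_-)$ is integral, which proves (a).

(b) Let $\cC=\cC(v,S)$, and replace $S$ by its preimage in $J^M(v)$ for very large $M$.
Substituting $\zeta^p$ for $\zeta$ embeds $S$ in $J^{pM}(pv)$. Let
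$\widehat\cC=\cC(pv,S)$. By $(*)$, applied to jets long enough to express the original
definition of $\cC^\circ$, the fixed set of $\widehat\cC$ is $\iota(\cC)$. So the $C_i$
with $\kappa_i=k$ are components of $C$. We compute the coefficient $c_i$ of each
component modulo $p$.

At a general point $\gamma$ of the component, $\widehat C$ is smooth. The nontrivial
isotypic parts of $T_{\iota\gamma}\widehat\cC^\circ$ consist of the sections
$$\zeta^a\xi(\zeta^p),\qquad 0<a<p,\quad\xi\in\zeta^MH^0(\Delta,\gamma^*T_Y).$$
Such a section is tangent to $\widehat C$ exactly when $\Pi(x)\xi$ has no terms
$\zeta^i$ with $i\geq m$. This condition does not involve $a$. So the normal space of
$C$ in $\widehat C$ contains each nontrivial character of $\mu_p$ with the same
multiplicity
$$\rho=(\dim\widehat C-\dim C)/(p-1).$$
By Wilson's theorem its Euler class is $(-u^{p-1})^\rho$ modulo $p$. Restrict
\eqref{cut} to the group $\mu_p$ and to a small ball about $\iota\gamma$. This gives
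$c_i\equiv(-1)^\rho$, the same value for every component.

The degree zero part of $\eu(\V'_-)$ is also $\pm1$ modulo $p$. Now (b) follows from
\eqref{frob}.
\end{proof}

So the classes $\sigma(\widehat\cC)$ can have large denominators. The next lemma says
that modulo $V$ their denominators are bounded.

\begin{lem}\label{bounded}
Let $\eta\in H_{\mathrm{even}}(W;\Z)$ annihilate $V$, and let $p>\max(d,k_0+n)$. Then
$\langle\sigma(\cC),\eta\rangle\in\Lambda=p^{-n-1}\Z_{(p)}$ for every arc variety
$\cC\subset\cZ_{pd}$.
\end{lem}

\begin{proof}
We argue by induction on the pole order of $\cC=\cC(v,S)$. Let $\ell(S)\in\Q/\Lambda$ be
the class of $\langle\sigma(\cC(v,S)),\eta\rangle$. By Proposition \ref{recursion} and
the induction hypothesis,
\begin{equation}\label{relation}
l\cdot\ell(S)=\sum_{S'}\ord_{S'}(g)\,\ell(S')
\end{equation}
for every nonzero rational function $g$ of weight $l$ on $S$. We must show that
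$\ell=0$.

Suppose first that $k(v)\geq k_0+n$. By a theorem of Brion \cite[Theorem 2.1]{Brion}, the
$\C^*$-equivariant Chow group of a variety is generated over $\Z[u]$ by the invariant
subvarieties, subject only to the relations $lu[S]=[\operatorname{div}g]$. So $\ell$
factors through the equivariant Chow group of $J^M(v)$, with $u$ acting as $1$. The
fibration \eqref{bundle} is locally an invariant open subset of an equivariant vector
bundle. By excision and homotopy invariance, the Chow group is therefore generated over
$\Z[u]$ by preimages of subvarieties of $D_v$. These have codimension at most $n$, so
their arc varieties have $k\geq k_0$. Their classes lie in $V$, and thus $\ell=0$.

Suppose now that $k(v)<k_0+n$. Choose $M_1$ so that the $M_1$-jet determines the contact
vector on $\cZ_{pd}$. Apply \eqref{relation} in turn to the coordinates of the $a_j$ with
$j\geq-M_1-3epd$ prime to $p$. Their weights are invertible in $\Z_{(p)}$, so we may
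assume that all of them vanish on $\cC$. If $\cC$ has no fixed point then
$\sigma(\cC)=0$. Otherwise $(*)$ shows that $v=pv'$ for some $v'$, and that the fixed set
lies in the closure of $\iota(\cZ(v'))$. We have $k(v')=k(v)/p<1$. Lemma \ref{smith}(a)
with $k=1$ gives $\langle\sigma(\cC),\eta\rangle\in\Lambda$.
\end{proof}

\begin{prop}\label{graded}
$V$ is a graded subspace of $H^{\mathrm{even}}(W;\Q)$.
\end{prop}

\begin{proof}
Let $\eta=\eta_0+\dots+\eta_i$ annihilate $V$, where $\eta_j\in H_{2j}(W;\Z)$. By
induction on $i$ it suffices to show that $\eta_i$ annihilates $V$.

Fix $\cC\subset\cZ_d$ such that $k=k(\cC)$ is an integer and $k\geq k_0$. For a large
prime $p$, take $\widehat\cC$ from Lemma \ref{smith}(b). Then
$$p^{k+i}\langle\sigma(\widehat\cC),\eta\rangle\equiv
\pm\langle\sigma_i(\cC),\eta_i\rangle\pmod p.$$
Since $k\geq n+2$, the left side lies in $p\Z_{(p)}$ by Lemma \ref{bounded}. The rational
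number $\langle\sigma_i(\cC),\eta_i\rangle$ does not depend on $p$, and its numerator is
divisible by every large prime. Hence it is zero.
\end{proof}

\subsection{Conclusion}

\begin{proof}[\emph{\textbf{Proof of Theorem \ref{main}}}]
Conditions (1) and (2) are equivalent by Lemma \ref{bend} and Proposition
\ref{positive}. A semi-dilation implies (2) by Theorem \ref{ZM}. If (2) holds, then
Propositions \ref{positive} and \ref{cycle} give $k\geq1$ and $c$ with
$\langle\delta c,[pt]\otimes u^{k-1}\rangle\neq0$, and $U^{k-1}c$ is a semi-dilation.
This proves the last assertion.

It remains to show that (2) implies (3) when $c_1(X)=0$ rationally. By Proposition
\ref{positive}, $V$ contains a class with nonzero component in degree zero. By
Proposition \ref{graded}, $1\in V$. Given $j\geq0$, we can therefore write
$1=\sum r_i\,\sigma(\cC_i)|_{u=1}$ with $r_i\in\Q$ and with integers $k(\cC_i)\geq j+1$.
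By \eqref{homog} this means
$$u^{-j-1}=\sum_ir_i\,u^{k(\cC_i)-j-1}\sigma(\cC_i).$$
Every arc variety carries a nonzero function of nonzero weight. So by Proposition
\ref{recursion} the rational span of the classes $\sigma(\cC)$ is closed under
multiplication by $u$, and it contains $u^{-j-1}$. The corresponding combination $c$ of
the classes of Proposition \ref{cycle} satisfies $\delta c=\pm1\otimes[\C P^j]$.
\end{proof}

\begin{proof}[\emph{\textbf{Proof of Corollary \ref{cor}}}]
Part (a) is the implication from (1) to (3). In part (b), $X$ is a hypersurface, so
$c_1(X)=0$. Suppose that $\sum q_i>h$, and let $x\in X$. For
$f_i(z)=x_i+\sum_{j=1}^{q_i}a_{ij}z^j$, the identity $P(f(z))=1$ consists of $h$
equations in the $\sum q_i$ unknowns $a_{ij}$. Zero is a solution, so the solution set
has positive dimension. Thus $X$ is $\A^1$-uniruled, and Theorems \ref{main} and
\ref{ZM} apply.

Suppose that $\sum q_i\leq h$. The weighted projective closure of $X$ is an orbifold
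with a smooth orbifold divisor at infinity. Along this divisor the volume form
$dx_0\wedge\dots\wedge dx_n/dP$ has pole order $\sum q_i-h+1\leq1$. It is therefore a
logarithmic form, and $\bar\kappa(X)\geq0$. By Theorem \ref{ZM} there is no dilation.
\end{proof}

\end{document}
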